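# Self-similar gravitational collapse is not generic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Larson–Penston collapse attracts an open set of radial data. We study whether any self-similar collapse, of any shape, can do so without symmetry. For the three-dimensional Euler–Poisson system with adiabatic exponent $1<\gamma\le\frac43$ the answer is no: in every Sobolev space $H^s$ of integer order $s\ge3$, the data that collapse with scale-invariant $H^s$ bounds form a meagre set. No profile or collapse rate is assumed. For the isothermal gas the same holds in $H^3$.

We also find explicit obstructions in the $C^\infty$ topology. If $\gamma>1$ and the initial vorticity has only nondegenerate zeros, the solution cannot converge to a self-similar profile. If $\gamma=1$, it cannot converge to the Larson–Penston profile. Finally, for the Einstein–Euler system with $p=\kappa\rho$ and $0<\kappa<\frac1{21}$, the data that collapse with a given scale-invariant $H^3$ bound are nowhere dense.

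## 1. Introduction and the main result

A self-gravitating barotropic gas in $\mathbb R^3$, with density $\rho>0$, velocity $u$ and potential $\Phi$, obeys the Euler–Poisson system
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u+\rho^{\gamma-2}\nabla\rho+\nabla\Phi=0,\qquad \Delta\Phi=\rho. \tag{1.1}$$
The pressure is $\rho^\gamma/\gamma$, and $\Phi$ vanishes at infinity. Throughout,
$$1\le\gamma\le\tfrac43,\qquad b=2-\gamma,\qquad \omega=\operatorname{curl}u.$$
The scaling of (1.1) allows collapsing solutions of the form
$$\rho=(T-t)^{-2}R(y),\qquad u=(T-t)^{b-1}U(y),\qquad y=x/(T-t)^b. \tag{1.2}$$

Radial profiles were found numerically by Larson [19], Penston [23] and Hunter [16] for $\gamma=1$, and by Yahil [28] for $\gamma>1$. Rigorous constructions are in [9, 11, 26]. Guo, Hadžić, Jang and Schrecker [12] proved that the Larson–Penston (LP) solution is nonlinearly stable under radial perturbations. This supports the *Similarity Hypothesis* [2], according to which collapsing flows tend to become self-similar.

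The question matters in general relativity as well. The relativistic LP solution contains a naked singularity [22, 10], and it is an attractor in spherically symmetric simulations [15].

It is therefore important to know whether self-similar collapse can be stable without symmetry. Linear analysis shows that radial profiles have a growing spin-up mode [14, 18], as do their relativistic counterparts when $\kappa<\frac19$ [8]. This does not settle the matter, since the flow could move to a different self-similar regime, which might rotate, oscillate or be chaotic. Rotating self-similar discs have indeed been proposed [25]. Nor is there an immediate obstruction from conservation of circulation. Compression along vortex lines does not amplify vorticity, and vorticity fields can have zeros that persist under perturbation.

Our main result treats these possibilities together.

**Theorem 1.1 (Informal statement).**

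1. *If $1<\gamma\le\frac43$, the data that collapse with scale-invariant $H^s$ bounds form a meagre subset of $H^s$, for every integer $s\ge3$. The data that converge to some self-similar profile are meagre also in $C^\infty$.*
2. *If $\gamma=1$, the first assertion holds in $H^3$, and the basin of attraction of the LP solution is meagre also in $C^\infty$.*
3. *For the Einstein–Euler system with $p=\kappa\rho$ and $0<\kappa<\frac1{21}$, the data that collapse with a given scale-invariant $H^3$ bound are nowhere dense in the corresponding topology.*

The precise statements are Theorems 2.3, 2.8 and 2.11. They concern the whole space of data, and their proofs need neither a classification of profiles nor spectral information about them.

Previous rigorous instability results for smooth fluid implosions start from particular backgrounds. Cicortas, Rodnianski and Sandine [6] show that the known regular self-similar implosions of the isentropic Euler equations, without gravity, are unstable to shock formation, and they conjecture that implosions are never generic. Their mechanism is acoustic and already acts in radial symmetry, where the LP solution is stable. Li, Li and Zhu [20] produce trapped surfaces from spherical naked singularities of the Einstein–Euler system, using metric perturbations that are small in $C^{1,\alpha}$. Our relativistic conclusion is weaker than trapped surface formation, but it applies to singularities of arbitrary shape, and the perturbations are small in a class in which the equations are classically well posed. The model for all such results is Christodoulou's theorem [5] on the spherically symmetric scalar field.

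Two limitations should be stated. We do not determine what a generic solution does instead, and in particular we do not prove weak cosmic censorship. Also, for $\gamma=1$ and $s\ge4$ one scenario remains open: collapse centred exactly at a zero of the initial vorticity.

### 1.1. Main ideas of the proof and outline

*Vortex lines.* The field $Z=\omega/\rho$ is frozen into the fluid, so its flow at any time is conjugate to its flow at time zero. Consider a core of density $M$, with radius equal to the Jeans length $\lambda=M^{-b/2}$, in which $|\omega|\lesssim M^{1/2}$. An orbit of $Z$ needs parameter time at least of order
$$\lambda M^{1/2}=M^{(\gamma-1)/2}$$
to cross it. This diverges exactly when $\gamma>1$.

A nondegenerate zero of a divergence-free field in three dimensions is hyperbolic. Near such a zero, or near a regular point, at most an exponentially small mass can linger that long. The mass of the core is only polynomially small. This contradiction is quantified by the spin-up inequality of Section 3.

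The argument fails if the core is assembled from a long thin tube around a recurrent vortex line. We exclude this in two ways.

*Stationary profiles.* Every profile has a Bernoulli function that increases along the self-similar trajectories. Near its minimum there is no exponential contraction, which localises the initial position of the core (Section 4). For incompressible self-similar flows, the Bernoulli function and the Cauchy formula at stagnation points were used by Constantin, Ignatova and Vicol [7].

*General collapse.* If scale-invariant bounds hold on an open set of data, they hold after adding a short vortical wave. The two polarisations of such a wave have a conserved determinant, so at least one is amplified when the wave is compressed. This limits how fast material line elements can contract, and Baire's theorem completes the proof (Sections 5 and 6).

Short-wave analysis of ideal fluids goes back to [13, 21]. Its conservation laws were applied to incompressible blow-up by Vasseur and Vishik [27]. For another use of Baire's theorem with small-scale perturbations, see [1]. We give a covariant version of the short-wave argument, which also yields the relativistic theorem (Section 7).

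## 2. Precise formulation of non-genericity

### 2.1. Function spaces

Let $s\ge3$ be an integer and put $\|W\|_{H^s_{\rm ul}}=\sup_x\|W\|_{H^s(B(x,1))}$. Let $\mathcal H^s$ be the closure of $C_b^\infty$ in this norm, and let $\mathcal H^\infty=C_b^\infty$ with its Fréchet topology. We write
$$\rho=\bar\rho\,e^{f},\qquad u=w\tilde u,\qquad \bar\rho=\langle x\rangle^{-4},\qquad w=\bar\rho^{(\gamma-1)/2},$$
and take $W_0=(f_0,\tilde u_0)\in\mathcal H^s$ as the datum. Such data have finite mass and bounded Mach number. The decay rate of the density is the one used in [12].

The following standard fact is reviewed in Appendix A.

**Proposition 2.1 (Cauchy stability).** *Each $W_0\in\mathcal H^s$ has a unique maximal solution $W$ on an interval $[0,T)$, locally bounded in $H^s_{\rm ul}$ and continuous in $C^1_b$. It is smooth if $W_0\in\mathcal H^\infty$.*

*Let $W_0^j$ be bounded in $\mathcal H^s$ and converge to $W_0$ in $L^2_{\rm ul}$, and let $T'<T$. For large $j$ the solutions $W^j$ exist on $[0,T']$. There they are bounded in $H^s_{\rm ul}$, converge to $W$ in $C_b^1$, and satisfy*
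$$\|W^j-W\|_{L^2_{\rm ul}}\le C\|W_0^j-W_0\|_{L^2_{\rm ul}}.$$

Let $\eta(t,X)$ be the flow of $u$, with $\eta(0,X)=X$. Put $F=\nabla_X\eta$ and $Z=\omega/\rho$. Conservation of mass and the Cauchy formula read
$$(\rho\circ\eta)\det F=\rho_0,\qquad Z\circ\eta=FZ_0. \tag{2.1}$$

### 2.2. Precise statement of the main theorem

Define the maximal density, the Jeans length and the core by
$$M(t)=\max_x\rho(t,x),\qquad \lambda(t)=M(t)^{-b/2},\qquad \mathcal C(t)=\{x:\rho(t,x)>M(t)/2\}.$$

**Definition 2.2.** For $K\ge1$, let $\mathcal A_K\subset\mathcal H^s$ consist of the data whose solution satisfies
$$\lambda\|\nabla\rho\|_{L^\infty(\mathcal C)}\le KM,\qquad \|\omega\|_{L^\infty(\mathcal C)}\le KM^{1/2},\qquad \lambda^{s-\frac52}\|\nabla^{s-1}\omega\|_{L^2(\mathcal C)}\le KM^{1/2} \tag{2.2}$$
at every time $t<T$ with $M(t)>K$.

A solution *collapses* if there are times $t_j<T$ and a bounded sequence of particles $X_j$ such that
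$$\rho(t_j,\eta(t_j,X_j))=M(t_j)\to\infty. \tag{2.3}$$
The collapse is of *Type I* if the datum lies in some $\mathcal A_K$.

**Theorem 2.3 (Main theorem).**

(a) *Let $\gamma>1$ and $s\ge3$, or let $\gamma=1$ and $s=3$. Then the data that undergo Type I collapse form a meagre subset of $\mathcal H^s$.*

(b) *Let $\gamma=1$ and $s\ge4$. Outside a meagre subset of $\mathcal H^s$, Type I collapse can occur only if every limit point of the particles $X_j$ in (2.3) is a zero of $\omega_0$.*

**Remark 2.4.** The bounds (2.2) hold if the solution, rescaled to unit maximal density and unit Jeans length, stays bounded in $H^s$ on a fixed ball containing the core. They are unaffected by changes of the collapse time, the centre, the orientation or the Galilean frame. They allow stationary, periodic and chaotic behaviour in similarity variables, and they prescribe no relation between $M$ and $T-t$.

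Since $\mathcal H^s$ is complete, a meagre set has empty interior. So in case (a) no self-similar collapse, and no family of them, is stable in $H^s$. The boundedness of $X_j$ only excludes matter arriving from spatial infinity.

### 2.3. Explicit obstructions

In this subsection the data belong to $\mathcal H^4$, so that $Z_0\in C^1$. No bounds on high derivatives of the solution are assumed.

**Definition 2.5.** A datum is *nondegenerate* if $\det\nabla\omega_0\ne0$ at every zero of $\omega_0$. A compact set $Q$ is *non-trapping* if every complete orbit of $Z_0$ contained in $Q$ is a nondegenerate zero.

Nondegenerate data are residual in $\mathcal H^s$ for $4\le s\le\infty$ (Lemma 3.1). For such data every point has a non-trapping neighbourhood (Lemma 3.2).

**Theorem 2.6 (Spin-up inequality).** *Let $Q$ be non-trapping. There is $c>0$, depending only on $Q$ and the datum, with the following property. If $t<T$ and $B(x,2r)\subset\eta(t,Q)$, then*
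$$\int_{B(x,2r)}|\omega(t)|\ \ge\ \frac{c\,r\,m}{\log(e+1/m)},\qquad m=\int_{B(x,r)}\rho(t). \tag{2.4}$$

Up to the logarithm, the mean rotation speed $r^{-2}\int|\omega|$ is thus at least of order $m/r$. This exceeds the Kepler speed $(m/r)^{1/2}$ once the potential well is deep.

**Definition 2.7.** Let $T<\infty$, let $x_*(t)$ be a $C^1$ curve, and put $\theta=T-t=e^{-\tau}$ and
$$R_\tau(y)=\theta^2\rho(t,x_*+\theta^by),\qquad U_\tau(y)=\theta^{1-b}\big(u(t,x_*+\theta^by)-\dot x_*\big).$$
A *profile* is a pair of smooth functions $R>0$ and $U$ on a closed ball $\bar B$ centred at $0$, such that the field $v=by+U$ points strictly outward on $\partial B$. The solution *converges to the profile* if, for some $x_*$, we have $(R_\tau,U_\tau)\to(R,U)$ in $C^0(\bar B)\times C^1(\bar B)$ as $\tau\to\infty$. A *source* is a zero of $v$ at which all eigenvalues of $\nabla v$ have positive real part.

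The outward condition holds on every large ball if $U=o(|y|)$. The origin is a source for the LP profile, since $\nabla v(0)=\frac13I$.

**Theorem 2.8 (Exclusion of profiles).**

(a) *If $\gamma>1$, a solution with nondegenerate data converges to no profile.*

(b) *Let $\gamma=1$, and suppose that a solution converges in $C^1\times C^2$ to a profile with a source $y_0$. Then $Z_0$ has a zero at which $\nabla Z_0$ has the same eigenvalues as $\nabla(R^{-1}\operatorname{curl}U)(y_0)$.*

*Consequently, the data converging in this sense to a given profile with a source are meagre in $\mathcal H^s$ for $4\le s\le\infty$. No nondegenerate datum converges in this sense to the LP profile.*

The next result gives a fixed direction of instability at every irrotational datum, for all $\gamma\in[1,\frac43]$. It applies in particular to the stable radial data of [12].

**Theorem 2.9 (Arbitrarily slow rotation).** *Add $\varepsilon\langle x\rangle^{-2}(-x_2,x_1,0)$, with $\varepsilon\ne0$, to the velocity of an irrotational datum. Suppose that the resulting solution has $T<\infty$ and that, for some $K$,*
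$$(T-t)^{1-b}|u|+(T-t)\big(|\omega|+\rho^{(\gamma-3)/2}|\nabla\rho|\big)\le K\quad\text{on }[0,T)\times\mathbb R^3. \tag{2.5}$$
*Then $(T-t)^2\rho\to0$ as $t\to T$, uniformly on each region $|x-x_*|\le A(T-t)^b$, where $x_*\in\mathbb R^3$ and $A>0$.*

### 2.4. The Einstein–Euler system

Consider
$$\mathrm{Ric}-\tfrac12\mathrm{Scal}\,g=(\rho+p)\,u^\flat\otimes u^\flat+pg,\qquad g(u,u)=-1,\qquad p=\kappa\rho,\quad 0<\kappa<1.$$
Introduce the particle density $n=\rho^{1/(1+\kappa)}$, the enthalpy $h=n^\kappa$ and the vorticity $\Omega=d(hu^\flat)$. The fluid equations take the form
$$\operatorname{div}(nu)=0,\qquad \iota_u\Omega=0. \tag{2.6}$$

Let $\bar g$ be a Riemannian metric and $\Theta$ a second fundamental form on a three-manifold $\Sigma$. With the appropriate sign convention for $\Theta$, the constraint equations are
$$\begin{aligned}E&:=\tfrac12\big(\mathrm{Scal}_{\bar g}+(\operatorname{tr}\Theta)^2-|\Theta|^2\big)=\rho\,\frac{1+\kappa|\mathbf v|^2}{1-|\mathbf v|^2},\\ J&:=\operatorname{div}\Theta-d\operatorname{tr}\Theta=\frac{(1+\kappa)\rho\,\mathbf v}{1-|\mathbf v|^2},\end{aligned} \tag{2.7}$$
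where $\mathbf v$ is the three-velocity. If $E>|J|$, they determine $\rho>0$ and $|\mathbf v|<1$ uniquely and smoothly.

We therefore let $\mathcal D^s$ be the space of smooth pairs $(\bar g,\Theta)$ with $E>|J|$, equipped with the topology of $H^{s+2}_{\rm loc}\times H^{s+1}_{\rm loc}$. This topology controls the fluid variables in $H^s_{\rm loc}$.

Let $\mathcal M^+$ be the maximal globally hyperbolic future development. Norms and balls in $\mathcal M^+$ refer to the Riemannian metric $g+2u^\flat\otimes u^\flat$. For $Q\subset\Sigma$, let $\mathcal F(Q)\subset\mathcal M^+$ be the union of the flow lines issuing from $Q$. Fix an open set $O\subset\Sigma$.

**Definition 2.10.** Put $L=\rho^{-1/2}$. For $K\ge1$, let $\mathcal E_K\subset\mathcal D^s$ consist of the data such that, at each $z\in\mathcal F(O)$ with $\rho(z)>K$,
$$L(z)|\nabla u(z)|\le K,\qquad L(z)^{s-2}\|\nabla^{s-1}\Omega\|_{L^2(B(z,L(z)/K))}\le Kh(z). \tag{2.8}$$
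A datum *collapses along* a compact set $Q\subset O$ if $\rho$ is unbounded on $\mathcal F(Q)$.

Both inequalities in (2.8) are invariant under rescaling of the metric.

**Theorem 2.11.** *Let $K\ge1$.*

(a) *If $s=3$ and $\kappa<\frac1{21}$, the data in $\mathcal E_K$ that collapse along some $Q$ are nowhere dense in $\mathcal D^s$.*

(b) *If $s\ge3$ and $\kappa<\frac1{4s-1}$, the data in $\mathcal E_K$ that collapse along some $Q$ on which $\Omega$ has no zero are nowhere dense in $\mathcal D^s$.*

The perturbations in the proof have compact support, so the theorem also holds in the usual weighted topologies for asymptotically flat data. The range in (a) contains the range $\kappa<0.0105$ in which the relativistic LP singularity is numerically found to be naked [22].

## 3. Vortex lines and the spin-up inequality

Let $\varphi_\sigma$ be the local flow of $Z_0$. It preserves the mass measure $\rho_0\,dX$, because $\operatorname{div}(\rho_0Z_0)=0$. By (2.1), the curves $\sigma\mapsto\eta(t,\varphi_\sigma X)$ are the orbits of $Z(t,\cdot)$.

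**Lemma 3.1.** *Let $4\le s\le\infty$ and $N>0$. The data for which all zeros of $\omega_0$ in $\bar B(0,N)$ are nondegenerate form an open dense subset of $\mathcal H^s$.*

*Proof.* Openness follows from compactness of the ball, since $\mathcal H^s$ controls $\omega_0$ in $C^1$.

For density, add $\frac12\chi(x)\,a\times x$ to $u_0$, where $a\in\mathbb R^3$ and $\chi\in C_c^\infty$ equals $1$ near the ball. There the vorticity becomes $\omega_0+a$. By Sard's theorem, $0$ is a regular value of this map for almost every $a$. $\square$

**Lemma 3.2 (Escape of vortex lines).** *Every sufficiently small closed ball about a regular point or a nondegenerate zero of $\omega_0$ is non-trapping. If $Q$ is non-trapping, the set*
$$Q_\ell=\{X:\varphi_\sigma X\in Q\text{ for all }|\sigma|\le\ell\}$$
*has mass at most $Ce^{-c\ell}$, with $c,C>0$ independent of $\ell\ge0$.*

*Proof.* Near a regular point, some coordinate increases at a definite rate along orbits, so every orbit leaves.

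At a nondegenerate zero $X_*$, the matrix $\nabla Z_0=\rho_0^{-1}\nabla\omega_0$ is invertible and trace-free. If it had eigenvalues $\pm i\beta$ with $\beta$ real, its third eigenvalue would vanish. It is therefore hyperbolic.

Split $X-X_*=x_++x_-$ into unstable and stable parts. In adapted norms and in a small neighbourhood of $X_*$,
$$\pm\frac d{d\sigma}|x_\pm|\ge2c|x_\pm|-\frac c2\big(|x_+|+|x_-|\big).$$
The cone $|x_+|\ge|x_-|$ is thus forward invariant, and $|x_+|$ grows at rate at least $c$ in it. The same holds backward in $\sigma$ for $|x_-|$ in the complementary cone. Hence
$$\varphi_\sigma X\text{ stays in the neighbourhood for }|\sigma|\le\ell\quad\Longrightarrow\quad|X-X_*|\le Ce^{-c\ell}. \tag{3.1}$$
This proves the first assertion.

Now let $Q$ be non-trapping. The compact sets $Q_\ell$ decrease to the finite set of zeros in $Q$. Choose disjoint open neighbourhoods of these zeros on which (3.1) holds. Their union contains $Q_{\ell_0}$ for some $\ell_0$. If $X\in Q_\ell$, then $\varphi_\sigma X\in Q_{\ell_0}$ for $|\sigma|\le\ell-\ell_0$. By connectedness this arc lies in a single neighbourhood, and (3.1) gives the mass bound. $\square$

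*Proof of Theorem 2.6.* Let $D_1\subset D_2\subset Q$ be the preimages of $B(x,r)$ and $B(x,2r)$ under $\eta(t,\cdot)$. By Lemma 3.2 there is $C'$, independent of $m$, such that $Q_\ell$ has mass at most $m/2$ for $\ell=C'\log(e+1/m)$.

For $X\in D_1\setminus Q_\ell$, let $I_X$ be the largest subinterval of $[-\ell,\ell]$ that contains $0$ and on which $\varphi_\sigma X\in D_2$. The orbit reaches $\partial D_2$ at an endpoint of $I_X$. Its image under $\eta(t,\cdot)$ thus crosses an annulus of width $r$, so
$$r\le\int_{I_X}|Z|\big(t,\eta(t,\varphi_\sigma X)\big)\,d\sigma.$$
Integrate over $D_1\setminus Q_\ell$ against $\rho_0\,dX$. For each $\sigma$, the map $\varphi_\sigma$ sends $\{X:\sigma\in I_X\}$ injectively into $D_2$ and preserves mass. Therefore
$$\frac{rm}2\le2\ell\int_{D_2}(|Z|\circ\eta)\,\rho_0\,dX=2\ell\int_{B(x,2r)}|\omega|\,dx.\qquad\square$$

*Proof of Theorem 2.9.* The third component of $\omega_0$ equals $2\varepsilon(1+x_3^2)\langle x\rangle^{-4}$. It has a strict sign, so $Z_0$ has no bounded complete orbit. In particular, every compact set is non-trapping. By (2.5), particles move a uniformly bounded distance before time $T$.

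Suppose the conclusion fails. Then there are times $t_j\to T$ and points $x_j$ such that, with $\theta_j=T-t_j$,
$$|x_j-x_*|\le A\theta_j^b,\qquad \rho(t_j,x_j)\gtrsim\theta_j^{-2}.$$

First let $\gamma>1$. By (2.5), $|\nabla\rho^{(\gamma-1)/2}|\lesssim\theta_j^{-1}$. Hence $\rho\gtrsim\theta_j^{-2}$ on a ball $B(x_j,2r)$ with $r\simeq\theta_j^b$. These balls consist of particles from a fixed compact set. Since $m/\log(e+1/m)$ increases with $m$, inequality (2.4) gives
$$\theta_j^{-1}\gtrsim\theta_j^{b-2}/|\log\theta_j|.$$
This is impossible because $b<1$.

Now let $\gamma=1$. Since $|u|\le K$, the maps $\eta(t,\cdot)$ converge uniformly as $t\to T$. The set $\mathcal S=\{X:\eta(T,X)=x_*\}$ is compact. It is nonempty, because it contains the limit points of $\eta(t_j,\cdot)^{-1}(x_*)$. For $X\in\mathcal S$ we have $|\eta(t_j,X)-x_*|\le K\theta_j$.

The bound on $\nabla\log\rho$ gives $\rho(t_j)\gtrsim\theta_j^{-2}$ on $B(x_*,(K+2)\theta_j)$. Hence $|Z(t_j)|\le C\theta_j$ there, with $C$ independent of $j$. For $X\in\mathcal S$ and $|\sigma|\le1/C$, the point $\eta(t_j,\varphi_\sigma X)$ therefore lies in this ball. Letting $j\to\infty$ gives $\varphi_\sigma X\in\mathcal S$. By iteration, $\mathcal S$ contains a complete orbit of $Z_0$, which is a contradiction. $\square$

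## 4. Exclusion of self-similar profiles

We use the notation of Definition 2.7. In this section
$$v_\tau=by+U_\tau,\qquad \Omega_\tau=\operatorname{curl}U_\tau=\theta\omega,\qquad \Omega=\operatorname{curl}U.$$
Particles move in the rescaled variables according to $dy/d\tau=v_\tau(y)$.

**Lemma 4.1 (Bernoulli function).** *Suppose that a solution converges to the profile $(R,U)$. Then there is a smooth function $H$ on $\bar B$ with*
$$\nabla H=(2b-1)v+v\times\Omega. \tag{4.1}$$
*The set $\mathcal N$ of its minimisers lies in the interior of $B$. At each point of $\mathcal N$, the field $v$ vanishes and all eigenvalues of $\nabla v$ have nonnegative real part.*

*Proof.* In the rescaled variables the vorticity equation is
$$\partial_\tau\Omega_\tau=\operatorname{curl}\big((2b-1)v_\tau+v_\tau\times\Omega_\tau\big).$$
Integrate over $[\tau,\tau+1]$ and let $\tau\to\infty$, in the sense of distributions. The right side of (4.1) is then curl-free, so $H$ exists. It satisfies
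$$v\cdot\nabla H=(2b-1)|v|^2,\qquad 2b-1>0. \tag{4.2}$$
On $\partial B$ the vector $-v$ points inward and strictly decreases $H$. Thus minimisers are interior, and (4.2) shows that $v$ vanishes at them.

At a minimiser, let $(\nabla v)e=\mu e$ with $0\ne e\in\mathbb C^3$. Differentiating (4.1) gives
$$(\nabla^2H)e=(2b-1)\mu e+\mu\,e\times\Omega.$$
Multiply by $\bar\mu\bar e$. Since $\bar e\cdot(e\times\Omega)$ is purely imaginary,
$$(\operatorname{Re}\mu)\;\bar e\cdot(\nabla^2H)e=(2b-1)|\mu|^2|e|^2.$$
The Hessian is nonnegative, so either $\mu=0$ or $\operatorname{Re}\mu>0$. $\square$

*Proof of Theorem 2.8(a).* Suppose that the solution converges to a profile, and put $\delta=(1-b)/4>0$.

*Step 1: The backward flow near $\mathcal N$.* By Lemma 4.1 and the Schur triangular form, $\|e^{-\ell\nabla v(y)}\|\le C(1+\ell)^2$ for $y\in\mathcal N$ and $\ell\ge0$. Fix $\ell$ so large that this is at most $\frac12e^{\delta\ell}$.

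The points of $\mathcal N$ are stationary for $v$, and $v_\tau\to v$ in $C^1$. Hence there are a neighbourhood $\mathcal N'\Subset B$ of $\mathcal N$ and a time $\tau_0$ with the following property. A particle lying in $\mathcal N'$ at a time $\tau\ge\tau_0$ stays in $B$ until time $\tau+\ell$, and the inverse of its linearised flow over $[\tau,\tau+\ell]$ has norm at most $e^{\delta\ell}$.

By Sard's theorem, choose a regular value $H_1>\min H$ such that $G=\{H\le H_1\}\subset\mathcal N'$. By (4.1), $v\ne0$ on $\partial G$. After increasing $\tau_0$, (4.2) gives $v_\tau\cdot\nabla H>0$ on $\partial G$ for $\tau\ge\tau_0$. So $G$ is invariant under the backward flow. The backward flow map $\Psi_\tau:G\to G$ from time $\tau$ to time $\tau_0$ therefore satisfies
$$\|\nabla\Psi_\tau\|\le Ce^{\delta\tau}.$$

*Step 2: The spin-up inequality.* Fix $y_0\in\mathcal N$. For large $\tau$ the ball $B(y_0,2e^{-2\delta\tau})$ lies in $G$, and its image under $\Psi_\tau$ has diameter $O(e^{-\delta\tau})$. Along a sequence $\tau\to\infty$, the initial positions of the particles in this ball thus converge to a single point. By Lemma 3.2, they eventually lie in a fixed non-trapping set.

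Apply (2.4) with $r=\theta^{b+2\delta}$. Here $m\simeq r^3\theta^{-2}$ and $|\omega|\lesssim\theta^{-1}$, so
$$\theta^{-1}\gtrsim\theta^{b+2\delta-2}/\tau.$$
Equivalently, $\tau e^{-2\delta\tau}\gtrsim1$, which is false for large $\tau$. $\square$

*Proof of Theorem 2.8(b).* Since $y_0$ is a source, there are an inner product, a closed ball $G$ about $y_0$ in the associated norm, and $\mu>0$ such that
$$\langle(\nabla v_\tau)e,e\rangle\ge\mu|e|^2\quad\text{on }G$$
for large $\tau$. As $v_\tau(y_0)\to0$, trajectories in $G$ satisfy
$$\frac d{d\tau}|y-y_0|\ge\mu|y-y_0|-o(1).$$
So $G$ is backward invariant at late times, and the compact sets of particles lying in $G$ at time $\tau$ are nested. Let $X_*$ belong to all of them. Its trajectory converges to $y_0$, since otherwise the same inequality would force it out of $G$.

Along this trajectory, (2.1) shows that $Y=\theta^{-1}Z=\Omega_\tau/R_\tau$ solves $Y'=(\nabla v_\tau)Y$. It is bounded, while every nonzero solution grows at least like $e^{\mu\tau}$. Hence $Z_0(X_*)=0$.

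Differentiating (2.1) at $X_*$ gives
$$F\,\nabla Z_0(X_*)\,F^{-1}=\nabla_xZ=\nabla_y(\Omega_\tau/R_\tau)\longrightarrow\nabla(\Omega/R)(y_0).$$
The left side has constant characteristic polynomial, which proves the claim about eigenvalues. For the LP profile $\Omega=0$, so the zero $X_*$ is degenerate.

Finally, put $D=\det\nabla(\Omega/R)(y_0)$. The data for which $Z_0$ has a zero in $\bar B(0,N)$ with $\det\nabla Z_0=D$ form a closed set. This set has empty interior. Indeed, by Lemma 3.1 we may first make the zeros in the ball nondegenerate, hence finite in number. Multiplying $u_0$ by a suitable constant near $1$ then makes all the determinants different from $D$. The union over $N\in\mathbb N$ is meagre. $\square$

## 5. Short vortical waves

We prove one lemma that serves both systems. Let $\mathcal U=[0,t_1)\times\mathcal O$, where $\mathcal O\subset\mathbb R^3$ is bounded and open, with coordinates $(t,X)$. Greek indices run from $0$ to $3$, and $i,j$ run from $1$ to $3$.

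An *ideal flow* on $\mathcal U$ consists of a smooth vector field $V$, a smooth one-form $\alpha$ and a smooth function $\mathfrak n>0$ such that
$$\iota_Vd\alpha=0,\qquad \partial_\mu(\mathfrak nV^\mu)=0. \tag{5.1}$$
Fix a background flow, smooth on $\overline{\mathcal U}$, in comoving coordinates, so that $V=\partial_t$. Then $d\alpha=\frac12\Omega_{ij}(X)\,dX^i\wedge dX^j$. Fix also a smooth positive definite matrix $q_{ij}(t,X)$, a smooth function $h>0$, and a Euclidean orthonormal basis $\xi,e_1,e_2$. We regard $\xi$ as a covector and put $\Pi=\operatorname{span}(e_1,e_2)$.

If $f_k-f=O(k^{-s})$ in $L^2(\mathcal U)$, we pass to a subsequence and define the *amplitude* $[f]$ as the weak $L^2$ limit of $k^se^{-ik\xi\cdot X}(f_k-f)$.

**Lemma 5.1.** *Let $(V_k,\alpha_k,\mathfrak n_k)$ be ideal flows with the following properties.*

(i) *They differ from the background by $O(k^{-s})$ in $L^2(\mathcal U)$. Moreover, $d\alpha_k\to d\alpha$ and $\mathfrak n_k\to\mathfrak n$ uniformly.*

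(ii) *For each $i$, the function $[\alpha_i]-hq_{ij}[V^j]$ is a multiple of $[\alpha_0]$.*

(iii) *At $t=0$, the functions $k^se^{-ik\xi\cdot X}(\alpha_k-\alpha)(e_a)$, $a=1,2$, converge weakly in $L^2(\mathcal O)$ to smooth limits $P^0_a$.*

*Then $[\alpha_0]=0$. For any smooth connection $\nabla$,*
$$e^{-ik\xi\cdot X}\nabla^{s-1}d\alpha_k\longrightarrow\mathcal T:=(i\xi)^{\otimes(s-1)}\otimes(i\xi\wedge[\alpha]) \tag{5.2}$$
*in distributions. For two such sequences, with initial amplitudes $P^{0,1},P^{0,2}\in\mathbb C^2$,*
$$\big(|\mathcal T^1|_q^2+|\mathcal T^2|_q^2\big)\sqrt{\det q}\ \ge\ 2\,|\xi|_q^{2s-1}\,\big|\det(P^{0,1},P^{0,2})\big|. \tag{5.3}$$

Two-forms are normed so that $|\xi\wedge a|_q=|\xi|_q|a|_q$ for $q$-orthogonal covectors.

*Proof.* Put
$$A_k=k^se^{-ik\xi\cdot X}(\alpha_k-\alpha),\qquad B_k=k^se^{-ik\xi\cdot X}(V_k-V).$$
Subtracting the first equations in (5.1) gives $\iota_Vd(\alpha_k-\alpha)+\iota_{V_k-V}d\alpha_k=0$. Its spatial components are
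$$\partial_tA_{k,i}-(\partial_i+ik\xi_i)A_{k,0}+B_k^\mu(d\alpha_k)_{\mu i}=0. \tag{5.4}$$
Dividing by $k$ and passing to the limit gives $[\alpha_0]=0$.

Similarly, subtract the two continuity equations and multiply by $k^{s-1}e^{-ik\xi\cdot X}$. In the limit, $\xi_j[V^j]=0$. The spatial part of $[V]$ is thus $\beta_1e_1+\beta_2e_2$ for some $\beta=(\beta_1,\beta_2)$. By (ii),
$$P:=\big([\alpha](e_1),[\alpha](e_2)\big)=h\,q_\Pi\,\beta,$$
where $q_\Pi$ is the matrix of $q$ restricted to $\Pi$.

Now contract (5.4) with $e_1$ and $e_2$. The term of size $k$ disappears, and the term containing $\partial_iA_{k,0}$ tends to zero in distributions. Testing against functions in $C_c^\infty([0,t_1)\times\mathcal O)$ and using (iii), we find
$$\partial_tP=h^{-1}\Omega(e_1,e_2)\begin{pmatrix}0&1\\-1&0\end{pmatrix}q_\Pi^{-1}P,\qquad P|_{t=0}=P^0.$$
This is a linear ordinary differential equation with smooth coefficients, so the weak solution is the classical one. The coefficient matrix is trace-free, being the product of an antisymmetric and a symmetric matrix. Hence $\det(P^1,P^2)$ is independent of $t$ for any two solutions.

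To prove (5.2), write $\alpha_k=\alpha+k^{-s}e^{ik\xi\cdot X}A_k$. The contribution of $\alpha$ tends to zero by the Riemann–Lebesgue lemma. In the other contribution, the term in which all $s$ derivatives fall on the exponential converges to $\mathcal T$. Every remaining term is a negative power of $k$ times a sequence bounded in distributions.

Finally, $|\mathcal T|_q=|\xi|_q^s|P|_{q_\Pi}$, where $|P|_{q_\Pi}$ is the norm of $P$ as a covector on $\Pi$. The cofactor formula gives $\det q_\Pi=|\xi|_q^2\det q$. Therefore
$$|P^1|_{q_\Pi}^2+|P^2|_{q_\Pi}^2\ge\frac{2|\det(P^1,P^2)|}{\sqrt{\det q_\Pi}}=\frac{2|\det(P^{0,1},P^{0,2})|}{|\xi|_q\sqrt{\det q}},$$
and (5.3) follows. $\square$

## 6. Proof of the Main Theorem

**Lemma 6.1.** *The set $\mathcal A_K$ is closed in $\mathcal H^s$.*

*Proof.* Let data in $\mathcal A_K$ converge to $W_0$, and fix $t<T$ with $M(t)>K$. By Proposition 2.1, the solutions at time $t$ converge in $C^1_b$ and weakly in $H^s_{\rm loc}$. In particular $M_j(t)\to M(t)$, and every compact subset of $\mathcal C(t)$ lies in $\mathcal C_j(t)$ for large $j$. The first two bounds in (2.2) pass to the limit directly, and the third by weak lower semicontinuity. $\square$

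The next estimate converts stability of the bounds (2.2) into a restriction on the flow map.

**Proposition 6.2 (Deformation bound).** *Let $W_0$ be an interior point of $\mathcal A_K$, and let $Q\subset\mathbb R^3$ be an open ball. There is $C$ such that*
$$\|F^{-1}(t,X)\|^{2s-1}\le C\,M(t)\,\lambda(t)^{5-2s} \tag{6.1}$$
*whenever $X\in Q$, $M(t)>K$ and $\eta(t,X)\in\mathcal C(t)$.*

*Proof.* Suppose that $\mathcal A_K$ contains the ball of radius $2\delta$ about $W_0$. By Proposition 2.1 and density, it suffices to prove (6.1) for data in $\mathcal H^\infty$ within distance $\delta$ of $W_0$, with $C$ depending only on $\delta,K,Q,s,\gamma$. Fix such a datum as the background, and fix $(t_0,X_0)$ as in the statement.

Choose a short compact interval $I\ni t_0$ and a small ball $\mathcal O\subset Q$ about $X_0$ such that $M(t)>K$ and $\eta(t,\overline{\mathcal O})\subset\mathcal C(t)$ for $t\in I$. Take $\chi\in C_c^\infty(\mathcal O)$ with $\int\chi^2=1$, and an orthonormal basis $\xi,e_1,e_2$. Keep $\rho_0$ fixed and set
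$$u^a_{0,k}=u_0+\varepsilon k^{-s}\chi(X)\cos(k\xi\cdot X)\,e_a,\qquad a=1,2.$$
As $k\to\infty$, the $\mathcal H^s$ norm of the perturbation has upper limit at most $C_Q\varepsilon$, where $C_Q$ does not depend on $\chi$. Choose $\varepsilon=\delta/(2C_Q)$. Then the perturbed data lie in $\mathcal A_K$ for large $k$.

Every smooth solution of (1.1) gives an ideal flow, with
$$V=\partial_t+u\cdot\nabla,\qquad \alpha=u\cdot dx-\Big(\tfrac12|u|^2+\int_1^\rho\varrho^{\gamma-2}d\varrho+\Phi\Big)dt.$$
We write all solutions in the Lagrangian coordinates of the background, so that $\mathfrak n_k=(\rho_k\circ\eta)\det F$. We check the hypotheses of Lemma 5.1 with $q=F^TF$ and $h=1$.

Hypothesis (i) follows from Proposition 2.1 and the bound on the potential in Appendix A. Note that the components of $d\alpha_k$ in Eulerian coordinates are those of $\omega_k$ and $u_k\times\omega_k$. Hypothesis (ii) holds because $(\alpha_k-\alpha)_i=q_{ij}V_k^j$ exactly. Hypothesis (iii) holds with $\det(P^{0,1},P^{0,2})=\varepsilon^2\chi^2/4$.

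For large $k$ and $t\in I$, the set $\eta(t,\mathcal O)$ lies in the core of each perturbed solution, whose maximal density exceeds $K$. Apply the last bound in (2.2) to these solutions and integrate over $I$. Weak lower semicontinuity, (5.2) and (5.3) give
$$\frac{\varepsilon^2}2\int_I\!\int\chi^2\,|F^{-T}\xi|^{2s-1}\,dX\,dt\le2K^2\int_IM\lambda^{5-2s}\,dt.$$
Divide by $|I|$, and shrink $I$ to $t_0$ and $\mathcal O$ to $X_0$. The number $\varepsilon$ stays fixed. Since $\xi$ is an arbitrary unit vector, (6.1) follows. $\square$

*Proof of Theorem 2.3.* By Lemma 6.1, each $\partial\mathcal A_K$ is nowhere dense. Remove from $\mathcal H^s$ the set $\bigcup_{K\in\mathbb N}\partial\mathcal A_K$ and, if $s\ge4$, the degenerate data. By Lemma 3.1, the removed set is meagre.

Suppose that a remaining datum undergoes Type I collapse. It lies in the interior of some $\mathcal A_K$. Let $t_j,X_j$ be as in (2.3), and put $x_j=\eta(t_j,X_j)$, $M_j=M(t_j)$ and $\lambda_j=\lambda(t_j)$. Pass to any subsequence along which $X_j\to X_*$, and apply Proposition 6.2 on a ball $Q$ about $X_*$.

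*Step 1: The case $s=3$.* By (2.1),
$$\|F^{-1}(t_j,X_j)\|\ge(\det F)^{-1/3}\gtrsim M_j^{1/3}.$$
Hence (6.1) gives $M_j^{5/3}\lesssim M_j^{1+b/2}\le M_j^{3/2}$. This is a contradiction for every $\gamma\ge1$.

*Step 2: The core approaches a zero of $\omega_0$.* Let $s\ge4$. Since $b\le1$, the right side of (6.1) is at most $CM^{(2s-3)/2}$. For particles from $Q$ that lie in the core, we obtain
$$\|F^{-1}\|\lesssim M^{\frac12-\frac1{2s-1}}.$$
Also $|Z|\le2KM^{-1/2}$ in the core. By (2.1),
$$|Z_0(X)|\lesssim M_j^{-\frac1{2s-1}}\qquad\text{if }X\in Q\text{ and }\eta(t_j,X)\in\mathcal C(t_j). \tag{6.2}$$
In particular $Z_0(X_*)=0$. This proves (b).

*Step 3: The case $\gamma>1$.* The zero $X_*$ is nondegenerate. Choose a non-trapping closed ball $Q'\subset Q$ about $X_*$ whose boundary contains no zero of $Z_0$.

Put $r_j=\lambda_j/(4K)$. The first bound in (2.2) gives $B(x_j,2r_j)\subset\mathcal C(t_j)$. The preimage of this ball under $\eta(t_j,\cdot)$ is connected and contains $X_j$. By (6.2), it does not meet $\partial Q'$ for large $j$. It therefore lies in $Q'$.

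Theorem 2.6 now applies, with $m\simeq M_j\lambda_j^3$. It yields
$$M_j^{1/2}\lambda_j^3\gtrsim\frac{M_j\lambda_j^4}{\log M_j},\qquad\text{that is,}\qquad M_j^{(\gamma-1)/2}\lesssim\log M_j.$$
This is impossible for $\gamma>1$, and (a) is proved. $\square$

## 7. The relativistic theorem

We use the following form of Cauchy stability (see Appendix A). Here $\nabla$ is the connection of the background metric.

**Proposition 7.1.** *Let $d\in\mathcal D^s$ and let $\mathcal K\subset\mathcal M^+$ be compact. There is a neighbourhood $\mathcal V$ of $\mathcal K$ in $\mathcal M^+$, and a compact domain $\Sigma_0\subset\Sigma$, with the following property. Let $d_k\in\mathcal D^s$ be bounded in $H^{s+2}\times H^{s+1}(\Sigma_0)$, and suppose that*
$$\delta_k=\|d_k-d\|_{H^2\times H^1(\Sigma_0)}\to0.$$
*Then, for large $k$, the set $\mathcal V$ embeds in the future development of $d_k$ by a map equal to the identity on $\Sigma$. On $\mathcal V$ the fields $(g_k,\nabla g_k,\rho_k,u_k)$ are bounded in $H^s$, converge to the background in $C^1$, and differ from it by $O(\delta_k)$ in $L^2$.*

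Let $\nabla_k$ be the connection of $g_k$. The tensor $\nabla_k-\nabla$ tends to zero in $H^{s-1}\cap L^\infty$, and $\Omega_k$ is bounded in the same space. The Moser product inequality therefore gives
$$\nabla_k^{s-1}\Omega_k-\nabla^{s-1}\Omega_k\to0\quad\text{in }L^2_{\rm loc}(\mathcal V). \tag{7.1}$$

*Proof of Theorem 2.11.* The set $\mathcal E_K$ is closed, as in Lemma 6.1. Indeed, the conditions $z\in\mathcal F(O)$ and $\rho(z)>K$ are stable under the convergence in Proposition 7.1, and each compact subset of $B(z,L(z)/K)$ eventually lies in the corresponding ball of the approximating solutions.

Thus $\partial\mathcal E_K$ is nowhere dense. It suffices to show that an interior point $d$ of $\mathcal E_K$ cannot collapse in the manner described in (a) or (b).

Suppose that $d$ collapses along $Q$. After subdividing $Q$, we may assume that it lies in one coordinate chart. Extend the coordinates $X$ to be constant along flow lines, and let $t$ be proper time from $\Sigma$. Put $q_{ij}=g_{ij}+u_iu_j$. Then $|\det g|=\det q$. By (2.6), the triple
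$$V=u=\partial_t,\qquad \alpha=hu^\flat,\qquad \mathfrak n=n\sqrt{\det q}$$
is an ideal flow. In particular $\mathfrak n$ is independent of $t$, so $\mathfrak n\simeq1$ on $\mathcal F(Q)$.

*Step 1: The perturbation.* Let $\xi,e_1,e_2$ be orthonormal in the chart. Let $\chi$ be supported near a point of $Q$, with $\int\chi^2dX=1$. Put $\phi_a=\bar g(e_a,\cdot)$. Keep $\bar g$ fixed and set
$$\Theta_k^a=\Theta+\varepsilon k^{-s-1}\chi\sin(k\xi\cdot X)\,(\xi\otimes\phi_a+\phi_a\otimes\xi).$$
There is $\varepsilon>0$, independent of $\chi$ and of the basis, such that these data lie in $\mathcal E_K$ for large $k$. They satisfy $\delta_k=O(k^{-s})$. Since $\xi$ and $\phi_a$ are $\bar g$-orthogonal, (2.7) gives
$$E_k-E=O(k^{-s-1}),\qquad J_k-J=\varepsilon k^{-s}\chi\cos(k\xi\cdot X)\,|\xi|_{\bar g}^2\,\phi_a+O(k^{-s-1}).$$

The restriction of $\alpha$ to $\Sigma$ is $\bar\alpha=h\mathbf v/\sqrt{1-|\mathbf v|^2}$, which is a positive multiple of $J$. At fixed $E$, the multiple depends only on $|J|$, and differentiation of (2.7) gives
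$$\frac{d\log|\bar\alpha|}{d\log|J|}=\frac1{1-|\mathbf v|^2}>0.$$
The differential of $J\mapsto\bar\alpha$ is therefore symmetric and positive definite with respect to $\bar g$. So hypothesis (iii) of Lemma 5.1 holds, with
$$|\det(P^{0,1},P^{0,2})|\ge c\,\varepsilon^2\chi^2,$$
where $c>0$ is uniform near $Q$.

Hypothesis (i) follows from Proposition 7.1. For (ii), note that $k^s(g_k-g)$ is bounded in $H^1$, hence precompact in $L^2_{\rm loc}$. Thus $[g]=0$, and
$$[\alpha]=[h]\,u^\flat+h\,g([u],\cdot).$$
Evaluating on $\partial_i+u_iu$ gives $[\alpha_i]+u_i[\alpha_0]=hq_{ij}[u^j]$, as required.

*Step 2: The deformation bound.* Take $z\in\mathcal F(Q)$ with $\rho(z)>3\max(K,\max_Q\rho)$. Where $\rho>K$, equations (2.6) and (2.8) give
$$|\partial_tL|\le2K,\qquad \big|\partial_t\log|\xi|_q\big|\le|\nabla u|\le K/L.$$
Follow the flow line backward from $z$ for proper time $L(z)/(4K)$. Along this segment $L$ stays between $\frac12L(z)$ and $\frac32L(z)$. So the segment remains in $\{\rho>K\}$ and does not reach $\Sigma$. It lies in $B(z,L(z)/K)$, and $|\xi|_q$ varies on it by at most a fixed factor.

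Choose the support of $\chi$ so small that the corresponding tube of flow lines around the segment is compactly contained in this ball. Apply the second bound in (2.8) to the perturbed solutions at $z$. Use (7.1), (5.2) and (5.3), and then let the support of $\chi$ shrink to a point. At $z$ we obtain
$$L\,|\xi|_q^{2s-1}\lesssim h^2L^{4-2s},$$
with a constant independent of $z$ and $\xi$. Since $h=n^\kappa$ and $L=n^{-(1+\kappa)/2}$, this reads
$$\max_{|\xi|=1}|\xi|_q\lesssim n^{\vartheta},\qquad \vartheta=\frac{4\kappa+(1+\kappa)(2s-3)}{2(2s-1)}. \tag{7.2}$$

*Step 3: Conclusion.* Conservation of particle number gives
$$\max_{|\xi|=1}|\xi|_q\ge(\det q)^{-1/6}\gtrsim n^{1/3}.$$
For $s=3$ we have $\vartheta=(3+7\kappa)/10$, which is less than $\frac13$ exactly when $\kappa<\frac1{21}$. In that case (7.2) bounds $n$ on $\mathcal F(Q)$, contradicting collapse. This proves (a).

For (b), write $\Omega=\mathfrak n\,\iota_Z(dX^1\wedge dX^2\wedge dX^3)$. The components of $Z$ are independent of $t$, and their Euclidean norm is bounded below on $Q$. By (2.8),
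$$n|Z|_q\simeq|\Omega|\lesssim h|\nabla u|\lesssim h/L.$$
Choosing $\xi$ parallel to $Z$ in the chart gives
$$1\lesssim\xi(Z)\le|\xi|_q|Z|_q\lesssim n^{\vartheta-\frac{1-3\kappa}2}.$$
The exponent is negative exactly when $\kappa<\frac1{4s-1}$. Again $n$ is bounded on $\mathcal F(Q)$, a contradiction. $\square$

## Appendix A. Cauchy stability

Propositions 2.1 and 7.1 are consequences of the classical theory of quasilinear symmetric hyperbolic systems [17]. We indicate how that theory applies.

**The Euler–Poisson system.** In the variables $W=(f,\tilde u)$, system (1.1) becomes
$$\begin{aligned}\partial_tf+w\tilde u\cdot\nabla f+w\operatorname{div}\tilde u&=-\tilde u\cdot\nabla w-w\tilde u\cdot\nabla\log\bar\rho,\\ \partial_t\tilde u+w\tilde u\cdot\nabla\tilde u+we^{(\gamma-1)f}\nabla f&=-(\tilde u\cdot\nabla w)\tilde u-we^{(\gamma-1)f}\nabla\log\bar\rho-w^{-1}\nabla\Phi.\end{aligned}$$
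Multiplying the first equation by $e^{(\gamma-1)f}$ makes the system symmetric. The coefficients $w$ and $\nabla\log\bar\rho$ belong to $C_b^\infty$.

The gravitational term is of lower order. Indeed $w^{-1}\le\langle x\rangle^2$, and for $m\ge0$
$$\|\Delta^{-1}(\bar\rho\psi)\|_{H^m_{\rm ul}}+\|\langle x\rangle^2\nabla\Delta^{-1}(\bar\rho\psi)\|_{H^m_{\rm ul}}\lesssim\|\psi\|_{H^m_{\rm ul}}.$$
To see this on $B(x,1)$, treat the part of the source near $x$ by local elliptic estimates. Sum the rest over unit cubes, using
$$\sum_{y\in\mathbb Z^3}\langle x-y\rangle^{-l}\langle y\rangle^{-4}\lesssim\langle x\rangle^{-l},\qquad l=1,2.$$

Now perform the usual energy estimates with the weights $e^{-\langle x-z\rangle}$, take the supremum over $z$, and apply Grönwall's inequality. For solutions $W,W'$ on $[0,T']$ this gives
$$\begin{aligned}\|W(t)\|_{H^m_{\rm ul}}&\le C\big(1+\|W(0)\|_{H^m_{\rm ul}}\big),\\ \|(W-W')(t)\|_{L^2_{\rm ul}}&\le C\|(W-W')(0)\|_{L^2_{\rm ul}},\end{aligned} \tag{A.1}$$
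where $C$ depends only on $m$, $T'$ and the $W^{1,\infty}$ norms of the solutions. The standard iteration yields existence, uniqueness, persistence of regularity, and continuation as long as the $W^{1,\infty}$ norm is bounded.

For the sequence in Proposition 2.1, (A.1) holds with uniform constants as long as $\|W^j-W\|_{W^{1,\infty}}\le1$. Since $s>\frac52$, interpolation between the two estimates shows that this difference tends to zero. A continuity argument extends the conclusion to $[0,T']$.

**The Einstein–Euler system.** Impose the wave gauge with target $g$ on the metrics $g_k$. For $\rho_k>0$ and $0<\kappa<1$, the reduced equations form a quasilinear symmetric hyperbolic system for $(g_k,\nabla g_k,\rho_k,u_k)$, and the constraints and gauge condition propagate [4]. The background solves the same system. By (2.7), the initial values are bounded in $H^s$ and differ from those of the background by $O(\delta_k)$ in $L^2$.

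The causal past of a compact neighbourhood of $\mathcal K$ in $\mathcal M^+$ is compact. As in the proof of Cauchy stability in [24, Chapter 15], it can be covered by finitely many truncated cones with strictly spacelike sides, arranged in successive thin time slabs. The sides remain spacelike for metrics uniformly close to $g$. On each cone the analogues of (A.1) hold, and the interpolation and continuity argument above applies. Induction over the slabs gives the estimates of Proposition 7.1. Uniqueness of the maximal development [3, 4] gives the embedding.
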